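\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\def\div{\operatorname{div}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Elliptic measure in arbitrary domains]{Elliptic measure in arbitrary domains: the dimension-free gap is exponential in the ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\re^{n+1}$, $n\ge2$, be an arbitrary domain, and let $L$ be a real divergence form operator, not necessarily symmetric, with measurable coefficients and ellipticity constant $\Lambda$. We show that the elliptic measure of $L$ is carried by a set of Hausdorff dimension at most $n+1-\Lambda^{-1}e^{-4\Lambda}$. The gap does not depend on $n$. We also show that it must decay exponentially: for large $\Lambda$ there is a symmetric operator, in a dimension comparable to $\Lambda$, whose elliptic measure has dimension at least $n+1-e^{-c\Lambda}$. The first result comes from an entropy inequality, and the second from a product of many planar mixing flows.
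\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

Much of the theory of the elliptic measure $\omega_L$ of an operator $L=-\div(A\nabla)$ compares it with Hausdorff measures on the boundary. The strongest conclusions require hypotheses on both the domain and the coefficients. For instance, Cavero, Hofmann and Martell \cite{CHM}, extending work of Fefferman, Kenig and Pipher \cite{FKP}, proved that in a 1-sided chord-arc domain the $A_\infty$ property of $\omega_L$ survives every symmetric change of $A$ that satisfies a Carleson measure condition. Without such a condition $\omega_L$ may be singular even in a ball \cite{CFK}. Here we ask what survives when both hypotheses are dropped. The natural quantity is then $\dim\omega_L$, the least Hausdorff dimension of a set of full measure.

For the Laplacian in the plane, $\dim\omega\le1$ by the theorems of Makarov \cite{Mak} and Jones and Wolff \cite{JW}. In $\re^{n+1}$, $n\ge2$, Bourgain \cite{Bou} showed that $\dim\omega\le n+1-b_n$ for some $b_n>0$, and Wolff \cite{Wol} that $b_n<1$. Bishop \cite{Bis} conjectured that the best gap is $1/n$. Explicit forms of Bourgain's argument give very small gaps \cite{BG,ABG}. Two recent papers show that the gap for the Laplacian does not tend to zero with $n$: it is at least $2/3$ by \cite{Gap}, and larger than $1-e^{-2}$ by a theorem of Badger and Jain \cite{BJ}.

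Less is known for variable coefficients. Sweezy's examples \cite{Swe} show that $\dim\omega_L$ can be arbitrarily close to $n+1$ if the ellipticity constant is allowed to be large. In the plane there are bounds in terms of the ellipticity, obtained by quasiconformal maps under additional hypotheses on the matrix or the domain \cite{Gui1}. In higher dimensions one may try to follow Bourgain, but the Harnack and Green function estimates involved deteriorate with $n$. The argument of \cite{BJ} uses the curvature of the level sets of subharmonic functions, which is not available for measurable coefficients.

We prove that a gap independent of $n$ is a consequence of ellipticity alone, and we find its size up to the constant in the exponent. For symmetric $A$, having ellipticity constant $\Lambda$ means that $\Lambda^{-1}\le A\le\Lambda$. The general case is in Definition \ref{def:ell}.

\begin{theorem}\label{main}
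The following hold.
\begin{enumerate}
\item[(a)] Let $\Omega\subset\re^{n+1}$, $n\ge2$, be any domain, and let $L$ be a real elliptic operator with constant $\Lambda$. Then $\omega_L$ is carried by a Borel set of zero $H^{n+1-b}$ measure, where $b=\Lambda^{-1}e^{-4\Lambda}$.
\item[(b)] There are absolute constants $c,C>0$ such that for every large multiple $n$ of $6$ there are a bounded domain $\Omega\subset\re^{n+1}$ and a real symmetric elliptic operator $L$ with constant $Cn$ for which $\dim\omega_L\ge n+1-e^{-cn}$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $\beta(\Lambda)$ be the infimum of $n+1-\dim\omega_L$ over all $n\ge2$, all domains in $\re^{n+1}$, and all real elliptic operators with constant $\Lambda$. There is an absolute constant $c>0$ such that, for all large $\Lambda$,
\[
e^{-5\Lambda}\le\beta(\Lambda)\le e^{-c\Lambda}.
\]
The same is true if only symmetric operators are allowed.
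\end{corollary}

The lower bound is (a), and the upper bound is (b) with $n$ the largest multiple of $6$ such that $Cn\le\Lambda$. We do not determine the constant in the exponent, and for $\Lambda=1$ our gap is smaller than those of \cite{Gap,BJ}. Part (a) has no analogue for packing dimension \cite{Gui2}.

The proof of (a) compares two densities: that of the $L$-diffusion a time $s$ before it exits, and that of $\omega_L$ smoothed by the ordinary heat flow. We show, in effect, that their relative entropy is at most $4\Lambda$ on average over scales. On the other hand, the first density lives in a region whose mass for the second is controlled by the dimension gap. The use of entropy for measurable coefficients goes back to Nash \cite{Nas}. Lemma \ref{lem:delay} is a variant of the coupling by change of measure in \cite{ATW}; see also \cite{AC}.

For (b) we prescribe an approximate Green function and its flux, and read off the coefficients, in the spirit of \cite{DM}. The flux follows a product of $n/2$ copies of the mixing flow of Alberti, Crippa and Mazzucato \cite{ACM}. By the law of large numbers it occupies exponentially small, almost disjoint sets at different scales, and so it can pass through $e^{cn}$ scales while staying spread out. We then absorb it by small holes, as in \cite{CM}, and take each hole to be a copy of the whole construction.

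Section \ref{sec:prelim} fixes notation and recalls known facts, and Section \ref{sec:aux} contains three lemmas. The two parts of Theorem \ref{main} are proved in Sections \ref{sec:a} and \ref{sec:b}. Section \ref{sec:app} gives an application to perturbations that vanish at the boundary.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
\begin{itemize}
\item We write $d=n+1\ge3$. Integrals are with respect to Lebesgue measure unless another measure is shown.
\item $P_t=e^{t\Delta}$ is the heat semigroup of $\re^d$, and $H^\alpha$ is Hausdorff measure.
\item In Section \ref{sec:a} constants may depend on $d$; they enter only through terms that vanish in the limit. In Section \ref{sec:b} the constants $c,C$ are absolute.
\end{itemize}

\subsection{Some definitions}
\begin{definition}\label{def:ell}
$L=-\div(A\nabla)$ is a \emph{real elliptic operator with constant} $\Lambda\ge1$ if $A$ is real and measurable, and almost everywhere
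\begin{equation}\label{ell}
|\xi|^2+|A\xi|^2\le(\Lambda+\Lambda^{-1})\,A\xi\cdot\xi,\qquad\xi\in\re^d.
\end{equation}
\end{definition}

Every bounded, uniformly elliptic real matrix satisfies \eqref{ell} for some $\Lambda$. The condition is convex in $A$. It is equivalent to $\|(A-I)(A+I)^{-1}\|\le\frac{\Lambda-1}{\Lambda+1}$, so it passes to $A^\top$. With $|\xi|_A=(A\xi\cdot\xi)^{1/2}$ it gives
\begin{equation}\label{ell2}
|A\xi\pm\xi|\le(\Lambda\pm1)\Lambda^{-1/2}|\xi|_A,\qquad |\xi|,\ |A\xi|\le\Lambda^{1/2}|\xi|_A .
\end{equation}
We extend $A$ by $I$ outside $\Omega$.

\begin{definition}
A pair of vectors $(\xi,F)$ is \emph{$\Lambda$-admissible} if $|\xi|^2+|F|^2\le(\Lambda+\Lambda^{-1})\,\xi\cdot F$.
\end{definition}

For such a pair there is a symmetric $A$ with \eqref{ell} and $A\xi=F$, depending measurably on the pair. Indeed, take $A=(I+S)(I-S)^{-1}$, where $S$ is a nonnegative multiple of a reflection which maps $F+\xi$ to $F-\xi$.

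\subsection{PDE estimates}
We use freely the maximum principle, the De Giorgi--Nash--Moser estimates and the Perron method; see \cite{HKM}. The elliptic measure of an unbounded domain is the increasing limit of those of its bounded truncations, so it suffices to consider bounded $\Omega$. By Harnack's inequality the measures $\omega_L^X$, $X\in\Omega$, are pairwise comparable.

Given $\rho\in C_c^\infty(\Omega)$, let $G\in W_0^{1,2}(\Omega)$ solve $-\div(A^\top\nabla G)=\rho$, and extend it by zero. Then
\begin{equation}\label{riesz}
\div(A^\top\nabla G)=\omega-\rho\ \text{ in }\re^d,\qquad\text{where }\ \omega=\int\omega_L^X\rho(X)\,dX .
\end{equation}
The averages of $|G|$ over $B(x,r)$ tend to $0$ with $r$ for all $x\in\partial\Omega$ outside a set of zero capacity, hence of dimension at most $d-2$ \cite[Chapters 5, 6 and 9]{AH}.

\begin{lemma}\label{lem:sup}
If $E\subset\partial\Omega$ is Borel and $\sup_X\omega_L^X(E)\le\theta$ for some $\theta\in(0,1)$, then $\omega_L(E)=0$.
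\end{lemma}
\begin{proof}
If $u$ is in the lower Perron class of $\mathbf 1_E$, then $u\le\theta$, so $u/\theta$ is in the same class. Hence $\omega_L^X(E)\le\theta\,\omega_L^X(E)$.
\end{proof}

\subsection{A mixing flow}
Let $\mathbb T^2=\re^2/\mathbb Z^2$.

\begin{lemma}[{\cite[Section 8]{ACM}; see also \cite[Section 4]{BD}}]\label{lem:mix}
There are a smooth function $\Theta$ and a smooth divergence-free field $\mathbf v$ on $\mathbb T^2\times[0,\infty)$ such that $\partial_t\Theta+\mathbf v\cdot\nabla\Theta=0$, $\int\Theta(\cdot,t)^2=1$, and
\[
|\partial_t^j\nabla^l\Theta|+5^t|\partial_t^j\nabla^l\mathbf v|\le C_{j,l}\,5^{lt},\qquad j,l\ge0 .
\]
For $k\le t\le k+1$, $\Theta(\cdot,t)$ has mean zero on each square of the grid of side $5^{-k}$.
\end{lemma}

In these references the $k$-th stage lasts one unit of time and consists of rescaled copies of finitely many smooth blocks of mean zero. We have reparametrized each stage so that it is stationary near its endpoints, and concatenated the stages. For $t<0$ we put $\mathbf v=0$ and $\Theta(\cdot,t)=\Theta(\cdot,0)$.

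\section{Auxiliary results}\label{sec:aux}

\begin{lemma}\label{lem:growth}
Let $G,\omega$ be as in \eqref{riesz} with $\rho\ge0$, and let $0<b<2$. Suppose that $x\in\partial\Omega$, that the averages of $G$ over $B(x,r)$ tend to $0$, and that $\omega(B(x,r))\le C_xr^{d-b}$ for all $r$. Then $G\le C_x'r^{2-b}$ a.e.\ in $B(x,r)$, for all $r$.
\end{lemma}
\begin{proof}
As $G$ is bounded, we may take $r$ so small that $\rho=0$ in $B_r=B(x,r)$. Let $h_r\ge G$ solve the adjoint equation in $B_r$ with $h_r-G\in W^{1,2}_0(B_r)$. The solution of $L\xi=1$ in $W_0^{1,2}(B_r)$ is $O(r^2)$. Testing with it gives $\int_{B_r}(h_r-G)\le Cr^2\omega(B_r)$.

In $B_{r/2}$ we have $0\le h_r-h_{r/2}\le h_r-G$. So Harnack's inequality gives $h_r(x)-h_{r/2}(x)\le CC_xr^{2-b}$. It also bounds $h_r(x)$ by a multiple of the average of $G+(h_r-G)$ over $B_r$, which tends to $0$. Summing over dyadic radii, $h_r(x)\le CC_xr^{2-b}$. Finally, $G\le h_r\le Ch_r(x)$ in $B_{r/2}$.
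\end{proof}

The next lemma compares a flow that has a drift with the heat flow. The drift may have infinite energy near time $0$, so we postpone it from time $r$ to time $\sqrt{rs}$.

\begin{lemma}\label{lem:delay}
Let $0<s<1$. Let $\nu_r\ge0$, $0<r\le s$, be functions supported in a fixed ball, depending continuously on $r$ in $L^1$, and converging weakly to a probability measure $\omega$ as $r\to0$. Suppose that for smooth $\xi$
\[
\frac d{dr}\int\nu_r\xi=\int\nu_r(\Delta\xi+V_r\cdot\nabla\xi)-\int k_r\xi,\qquad k_r\ge0 .
\]
Then, for every uniformly continuous $\Phi$ with $s\le\Phi\le1$,
\[
\int\nu_s\log\Phi\le\log\int\Phi\,P_s\omega+\frac12\int_0^s\sqrt{\frac rs}\int\nu_r|V_r|^2\,dr+\log\frac1s\int_0^s\!\!\int k_r\,dr .
\]
\end{lemma}
\begin{proof}
Put $\tau=\sqrt{rs}$, $h=\log P_{s-\tau}\Phi$ and $\xi_r=P_{\tau-r}h$, so that $\log s\le\xi_r\le0$. We have $\partial_\tau h=-\Delta h-|\nabla h|^2$. Therefore
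\[
\partial_r\xi_r=-\Delta\xi_r-\tau'P_{\tau-r}|\nabla h|^2\le-\Delta\xi_r-\tau'|\nabla\xi_r|^2,
\]
and
\[
\frac d{dr}\int\nu_r\xi_r\le\frac1{4\tau'}\int\nu_r|V_r|^2+\log\frac1s\int k_r,\qquad \tau'=\frac12\sqrt{\frac sr}.
\]
Integrate in $r$. At $r=s$ we get $\int\nu_s\log\Phi$. At $r=0$ we get $\int\log P_s\Phi\,d\omega$, which is at most $\log\int\Phi P_s\omega$ by Jensen's inequality.
\end{proof}

An \emph{obstacle} is a pair $(K,A)$, where $K\subset B(0,4)$ is a finite union of closed balls, and $A$ is symmetric, satisfies \eqref{ell}, and equals $I$ outside $B(0,4)$. Its \emph{potential} $U$ is the continuous function that solves $LU=0$ off $K$, vanishes on $K$, and tends to $1$ at infinity. The measure $\mu=\div(A\nabla U)\ge0$ is its \emph{equilibrium measure}, and $\mu(K)$ is its \emph{capacity}. A dilation by $\lambda$ multiplies the capacity by $\lambda^{d-2}$.

\begin{lemma}\label{lem:local}
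There is an absolute constant $C$ with the following property. Let $(K,A)$ be an obstacle and $T\ge Cd$. Let $v\ge0$ be continuous in $\overline{B(0,T^2)}$, vanish on $K$, and solve $Lv=0$ off $K$. Let $\bar v$ be its mean over $\partial B(0,T^2)$. Then, in $B(0,T)$,
\[
|v-\bar vU|\le\frac{Cd}T\,\bar vU,\qquad|\div(A\nabla v)-\bar v\mu|\le\frac{Cd}T\,\bar v\mu .
\]
\end{lemma}
\begin{proof}
Let $v_0$ be harmonic in $B(0,T^2)$ with the same boundary values as $v$. By the Poisson formula, $v_0=\bar v(1+O(d/T))$ in $B(0,T)$. Let $M=\max_{|X|=4}v$. For $|X|\ge4$ the maximum principle gives
\[
|v-v_0|\le\max(M,2\bar v)(4/|X|)^{d-2},\qquad 0\le1-U\le(4/|X|)^{d-2}.
\]
Since $M\le\max_{|X|=8}v$, it follows that $M\le4\bar v$. The first estimate now holds on $|X|=T$, and hence inside. The second follows from the first, because a nonnegative solution vanishing on $K$ is a subsolution across $K$.
\end{proof}

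\section{Proof of Theorem \ref{main}(a)}\label{sec:a}

Let $\Omega$ be bounded. Fix $0\le\rho\in C_c^\infty(\Omega)$ with $\int\rho=1$, and let $G$ and $\omega$ be as in \eqref{riesz}. Put
\[
f_t=P_t\omega,\qquad E(t)=\int f_t\log\Big(f_t+\frac Gt\Big).
\]
The main point is that for $m\ge1$, $0<t<1/2$ and $\tau=\log(1/t)$,
\begin{equation}\label{key}
0\le\log\Big(\frac1{2m}+\frac{9\Lambda}8\,\frac{E(t)+C}\tau\Big)+\frac{4\Lambda m}{7e}\,\frac{E(t)+C}\tau+4\Lambda+\frac C\tau .
\end{equation}
Here and in Steps 0--3, $C$ depends only on $d$, $\Lambda$, $m$, $\diam\Omega$, $\rho$, and a cutoff $\zeta\in C_c^\infty(\Omega)$ equal to $1$ on $\supp\rho$.

\subsection{Step 0}
It suffices to prove \eqref{key} when $A$ and $\Omega$ are smooth. Indeed, mollify $A$, and exhaust $\Omega$ by smooth domains containing $\supp\zeta$. The corresponding functions $G_j$ are uniformly bounded, and converge to $G$ weakly in $W_0^{1,2}(\Omega)$. By \eqref{riesz} the measures converge weakly, and so $E_j(t)\to E(t)$. We assume smoothness in Steps 1--3, and fix $M\le C$ with $G\le M$.

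\subsection{Step 1}
Let $u_s$ solve $\partial_su=\div(A\nabla u)$ in $\Omega$, with $u_0=1$ and zero lateral values. Put $\varphi_s=-\partial_su_s$ and $\nu_s=G\varphi_s$, extended by zero. The function $\varphi$ is a positive solution of the same equation. By Hopf's lemma, $G$, $u_s$ and $\varphi_s$ are comparable to the distance to $\partial\Omega$, locally uniformly in $s>0$. This justifies the integrations by parts below.

We have $\int\nu_s=\int\rho u_s\le1$. Also $\int\xi\nu_s=-\int u_s\div(A^\top\nabla(\xi G))$ for smooth $\xi$, so $\nu_s\to\omega$ weakly as $s\to0$. Next,
\begin{equation}\label{phi}
\varphi_s\le\frac Cs,\qquad\int_0^s\!\!\int\rho\varphi_r\,dr=\int\rho(1-u_s)\le C\sqrt s .
\end{equation}
For the first bound, Aronson's upper estimate \cite{Aro} bounds $\varphi_s$ by the convolution of $\varphi_r$ with a fixed Gaussian of width $\approx\sqrt s$ and mass $C$, for every $r<s/2$. Average in $r$ and use $\int\varphi_r\,dr\le1$. The second bound follows from $\frac d{ds}\int(1-u_s)^2\zeta^2\le C$.

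Integrating by parts, we see that $\nu$ satisfies the equation in Lemma \ref{lem:delay} with
\[
k=\rho\varphi,\qquad V=(I+A^\top)\nabla\log G+(I-A)\nabla\log\varphi .
\]
Let $\alpha(s)=\int\nu_s|\nabla\log G|_A^2$ and $\beta(s)=\int\nu_s|\nabla\log\varphi_s|_A^2$. By \eqref{ell2} and the Cauchy--Schwarz inequality,
\[
\mathcal V(s):=\int\nu_s|V_s|^2\le2(\Lambda+1)\alpha(s)+2(\Lambda-1)\beta(s).
\]
Let $0<r\le1$. Testing the equation for $G$ with $u_r\log(G/M)$, we get
\begin{align*}
\int_r^1\alpha&\le\int u_r\frac{|\nabla G|_A^2}G=\int\rho u_r\log\frac GM+\int\nu_r\Big(1+\log\frac MG\Big)\\
&\le1+\log\frac1r+\int\nu_r\frac{Mr}G\le\log\frac1r+C,
\end{align*}
where the last step uses \eqref{phi}. Moreover $\frac d{ds}\int G\varphi\log\varphi=-\beta-\int\rho\varphi\log\varphi$. With \eqref{phi} and $x\log x\ge-1$, this gives $\int_r^1\beta\le\log\frac1r+C$. Altogether,
\begin{equation}\label{energy}
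\int_r^1\mathcal V\le4\Lambda\log\frac1r+C .
\end{equation}

\subsection{Step 2}
Define
\[
g_s=\frac G{msf_s},\qquad\mathcal P(s)=\int f_s\min(1,g_s),\qquad\mathcal Q(s)=s\int f_s\varphi_s .
\]
Take $\Phi=\max(s,\min(1,g_s))$ in Lemma \ref{lem:delay}. Since $\log\Phi\ge-1/(eg_s)$, we obtain
\[
0\le\frac me\mathcal Q(s)+\log(\mathcal P(s)+s)+\frac12\int_0^s\sqrt{\frac rs}\,\mathcal V(r)\,dr+C\sqrt s\log\frac1s .
\]
Integrate over $(t,1)$ against $ds/s$. By Fubini's theorem and \eqref{energy}, the third term contributes at most
\[
\int_0^1\mathcal V(r)\min\Big(1,\sqrt{\frac rt}\Big)dr=\int_0^t\frac1{2\sqrt{xt}}\int_x^1\mathcal V(r)\,dr\,dx\le4\Lambda\tau+C .
\]
Dividing by $\tau$ and using Jensen's inequality,
\begin{equation}\label{lower}
0\le\log\Big(\frac1\tau+\frac1\tau\int_t^1\mathcal P\,\frac{ds}s\Big)+\frac m{e\tau}\int_t^1\mathcal Q\,\frac{ds}s+4\Lambda+\frac C\tau .
\end{equation}

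\subsection{Step 3}
We now bound $\mathcal P$ and $\mathcal Q$ by the Fisher information of $f$. Let $H(s)=\int f_s\log f_s$ and $\mathcal I(s)=\int|\nabla f_s|^2/f_s=-H'(s)$. Then $\int_t^1\mathcal I\le H(t)+C$.

Define $\Psi$ on $[0,1]$ by $\Psi(0)=0$ and $1+2\Psi'(x)=8/(8-7x)$. Then $\Psi'(0)=0$ and $(1+2\Psi')^2=\frac{16}7\Psi''$. Integrating by parts and using \eqref{ell2},
\begin{align*}
\int f\varphi+\frac d{ds}\int f\,(u+\Psi(u))
&=-\int\nabla f\cdot\big((1+\Psi')\nabla u+\Psi'A\nabla u\big)-\int f\Psi''|\nabla u|_A^2\\
&\le\int\Lambda^{1/2}(1+2\Psi')|\nabla f||\nabla u|_A-\int f\Psi''|\nabla u|_A^2\le\frac{4\Lambda}7\,\mathcal I .
\end{align*}
Hence
\begin{equation}\label{Q}
\int_t^1\mathcal Q\,\frac{ds}s\le\frac{4\Lambda}7(H(t)+C).
\end{equation}

Next let $D(s)=\int f_s\,(\min(1,g_s)+\log^+g_s)\ge0$, and write $p=\nabla\log f$ and $q=\nabla\log g$. Differentiation gives
\[
\mathcal P+sD'=s\int\Delta f\,\log^+g=-s\int_{\{g>1\}}f\,p\cdot q .
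\]
Test the equation for $G$ with $(1-1/g)_+\le1$. Since $\nabla\log G=p+q$, we find
\[
s\int_{\{g>1\}}f\,\big(|q|_A^2+p\cdot Aq\big)\le\frac1m .
\]
Combining these two facts with \eqref{ell2},
\[
\mathcal P+sD'\le\frac1{2m}+s\int_{\{g>1\}}f\Big(\frac32\Lambda^{1/2}|p||q|_A-\frac12|q|_A^2\Big)\le\frac1{2m}+\frac{9\Lambda}8\,s\,\mathcal I .
\]
Now $H(t)\le E(t)$ and $H(t)+D(t)\le E(t)+1$. As $9\Lambda/8\ge1$, it follows that
\[
\int_t^1\mathcal P\,\frac{ds}s\le\frac\tau{2m}+\frac{9\Lambda}8(H(t)+C)+D(t)\le\frac\tau{2m}+\frac{9\Lambda}8(E(t)+C).
\]
This, \eqref{Q} and \eqref{lower} prove \eqref{key}.

\subsection{Step 4}
We return to general $\Omega$ and $A$. Let $b=\Lambda^{-1}e^{-4\Lambda}$, $\kappa=b/2$ and $m=4/(3\Lambda\kappa)$. If $(E(t)+C)/\tau$ is replaced by $\kappa$ and $C/\tau$ by $0$, the right side of \eqref{key} becomes
\[
\log\frac34+\frac{16}{21e}<-0.287+0.281<0 .
\]
So there is $\kappa_*>\kappa$, depending only on $\Lambda$, such that $\liminf_{t\to0}E(t)/\tau\ge\kappa_*$.

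Let $S$ be the set of $x\in\partial\Omega$ with $\limsup_{r\to0}r^{b-d}\omega(B(x,r))=\infty$. It does not depend on $\rho$, and $H^{d-b}(S)=0$ by the Vitali covering lemma. On $\partial\Omega\setminus S$ we have $\omega\ll H^{d-b}$, so Lemma \ref{lem:growth} applies at $\omega$-a.e.\ point there. At such a point
\[
f_{2t}(x)+t^{-1}P_tG(x)\le C_xt^{-\kappa},\qquad0<t<1,
\]
while at every point the left side is at most $Ct^{-d/2}$. By Jensen's inequality,
\[
E(t)=\int P_t\log\Big(f_t+\frac Gt\Big)d\omega\le\int\log\Big(f_{2t}+\frac{P_tG}t\Big)d\omega .
\]
Fatou's lemma now gives $\kappa_*\le\kappa+\frac d2\omega(S)$. Letting $\rho$ concentrate at a point, we get $\omega_L^X(S)\ge2(\kappa_*-\kappa)/d$ for every $X\in\Omega$. By Lemma \ref{lem:sup}, $\omega_L(\partial\Omega\setminus S)=0$. This proves Theorem \ref{main}(a).

\section{Proof of Theorem \ref{main}(b)}\label{sec:b}

Let $N$ be a large multiple of $3$, $n=2N$ and $d=2N+1$. We write $X=(y,z)$ with $y=(y^1,\dots,y^N)\in\re^{2N}$. The letter $\eta$ stands for a positive quantity which is at most $Ce^{-cN}$ and may change from line to line.

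\subsection{Step 0}
We first construct a moving family of densities. Let $\varepsilon_0,\varepsilon_1$ be small absolute constants and $t_0=\lceil N/\varepsilon_0\rceil$. Choose smooth nondecreasing functions $a,b,p$ on $\re$ as follows.
\begin{itemize}
\item $a=0$ for $t\le0$, and $a=a_0:=1/(2\|\Theta\|_\infty)$ for $t\ge t_0$. Its derivatives are $O(\varepsilon_0/N)$ and vanish near the integers.
\item $b=0$ for $t\le t_0$, and $b'=\varepsilon_15^{-t}$ for $t\ge t_0+1$. Its derivatives are $O(5^{-t})$.
\item $p(t)=t$ for $t\le t_0+2$, and $p$ is constant for $t\ge t_0+3$. Its derivatives are bounded, and $p'\le1$.
\end{itemize}
For $k<t<k+1$, integrate $\Theta$ successively in the two variables on each grid square. This gives a field $R$, linear in $\Theta$ and with zero normal component on the grid, such that $\div R=\Theta$ and $|\partial_t^jR|\le C_j5^{-t}$. Let $e_i$ take each of the values $(0,0)$, $(1,0)$, $(0,1)$ for $N/3$ indices $i$, and put
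\[
n^i_t=1+a\,\Theta(\cdot-be_i,t),\qquad v^i_t=\mathbf v(\cdot-be_i,t)+b'e_i-a'R/n^i_t .
\]
For $(s,y)\in\re\times\mathbb T^{2N}$ define
\[
\nu_t=\sqrt{\frac N{2\pi}}\,e^{-N(s-p(t))^2/2}\prod_{i=1}^Nn^i_t(y^i),\qquad V_t=(p',v^1_t(y^1),\dots,v_t^N(y^N)).
\]
Then $\nu_t$ is a probability density, $\partial_t\nu+\div(\nu V)=0$, and $|\div V|+|\partial_t\div V|\le C\varepsilon_0$. Put $\psi_t=\log\nu_t$, $H(t)=\int\nu_t\psi_t$ and $\hat\psi_t=\psi_t-H(t)$. Since $H'=-\int\nu\div V$, we have $|H(t)-H(t')|\le C|p(t)-p(t')|$.

We claim that
\begin{equation}\label{sep}
\int\nu_t(\psi_t-\psi_{t'})\ge cN\min(1,|t-t'|^2).
\end{equation}
The left side is at least $\frac N2|p(t)-p(t')|^2+c\sum_i\|n^i_t-n^i_{t'}\|_2^2$. This bound is symmetric, so let $t<t'$. If $t\le t_0+1$, the first term suffices. Otherwise let $\gamma=b(t')-b(t)\approx\varepsilon_15^{-t}\min(1,t'-t)$. For a coordinate vector $e$, the triangle inequality gives
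\[
\|\Theta_t-\Theta_{t'}\|_2+\|\Theta_t(\cdot+\gamma e)-\Theta_{t'}\|_2\ge\|\Theta_t(\cdot+\gamma e)-\Theta_t\|_2\ge\gamma\|\partial_e\Theta_t\|_2-C\gamma^225^t .
\]
By Poincar\'e's inequality on the grid squares, $\|\partial_e\Theta_t\|_2\ge c5^t$ for one of the two choices of $e$. Fixing $\varepsilon_1$ small, we obtain \eqref{sep}. The term $\frac N2|p(t)-p(t')|^2$ also absorbs $H(t)-H(t')$, so that
\begin{equation}\label{sep2}
\int\nu_t\hat\psi_{t'}\le C-cN\min(1,|t-t'|^2).
\end{equation}

Let $I(t)=\int\nu(\partial_t\psi)^2$. By \eqref{sep}, $I\ge cN$. Also $I$ and its derivatives are $O(N)$, and $I=N$ for $t\le0$. We reparametrize $t>0$ so that $I\equiv N$, multiplying $V$ by the corresponding factor. All the estimates above persist, with $5^{-t}$ replaced by a function $r(t)$ such that $c\le-r'/r\le C$. These constants do not depend on $\varepsilon_0$.

With $j=\partial_t\psi$ we have $\partial_t^2\nu=-\div(\nu\,\partial_tV+j\nu V)$ and $\int j^3\nu=2\int j\nu V\cdot\nabla j$. Hence $I'=\int(2j\,\partial_t^2\nu-j^3\nu)=2\int\nu\,\partial_tV\cdot\nabla j$. Therefore
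\begin{equation}\label{means}
\int\nu\,\partial_t^2\psi=-N,\qquad\int\nu\,\partial_tV\cdot\nabla\partial_t\psi=0,\qquad\Big|\int\nu\,\partial_tV\cdot\nabla\psi\Big|\le C .
\end{equation}

\subsection{Step 1}
Next we construct a periodic approximate solution in the half-space. Put $z=\sqrt N\,5^{-s}$ and $J=|dz/ds|$. From now on we regard $V_t$ as a vector field in $(y,z)$, and norms and gradients are Euclidean in $(y,z)$. Pairings such as $V\cdot\nabla\psi$ are unchanged. The notation $\div V$ keeps its meaning from Step 0, and $\nu_t(\cdot)$ denotes the probability $\nu_t\,ds\,dy$.

Let $\delta>0$ be a small absolute constant. Choose $\varepsilon=c\delta^2$ so that the right side of \eqref{sep2} is at most $-4\varepsilon N$ when $|t-t'|\ge\delta$. Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
\chi_t=\chi(\hat\psi_t+\varepsilon N),\qquad w(t)=N^{-1/2}r(t)^25^{p(t)} .
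\]
Then $c_0\le-w'/w\le C$, with $c_0>0$ independent of $\varepsilon_0$. On $\supp\chi_t$ we have $|s-p(t)|\le C$, and so
\begin{equation}\label{sizes}
J\approx r^2/w,\qquad|V|\le C\sqrt N\,r,\qquad|\nabla\psi|\le C\sqrt N/r .
\end{equation}
For a final time $t_*$ to be chosen, define
\[
G_0=\int_{-\infty}^{t_*}\chi_t^2\nu_tw\,dt,\qquad F_0=-\frac1J\int_{-\infty}^{t_*}\chi_t^2\nu_tV_t\,dt,\qquad\sigma_0=\frac{\chi_{t_*}^2\nu_{t_*}}J .
\]
By the Cauchy--Schwarz inequality and the continuity equation,
\begin{gather}
\frac{|F_0|^2+|\nabla G_0|^2}{G_0}\le\frac{CN}J\int_{-\infty}^{t_*}\nu_t\mathbf 1_{\{\chi_t>0\}}\,dt,\label{crude}\\
\div F_0-\sigma_0=-\frac1J\int_0^{t_*}\nu_t\,(\partial_t+V\cdot\nabla)\chi_t^2\,dt .\label{divF}
\end{gather}
Note that $|(\partial_t+V\cdot\nabla)\hat\psi|=|\div V+H'|\le C$, and that this quantity vanishes for $t\le0$.

For $t\le t_*$, call a point \emph{$t$-typical} if
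\begin{enumerate}
\item[(i)] $|s-p(t)|\le1$ and $\hat\psi_t\ge-\varepsilon N/4$;
\item[(ii)] $\hat\psi_{t'}\le-2\varepsilon N$ for all $t'\le t_*$ with $|t'-t|\ge\delta$;
\item[(iii)] $|\partial_t^2\psi+N|+|\partial_tV\cdot\nabla\partial_t\psi|+|\partial_tV\cdot\nabla\psi|\le\delta N$ at time $t$.
\end{enumerate}
Condition (ii) follows from (i) unless $|p(t')-p(t)|\le C$. In that range, each quantity in (i)--(iii) is a sum of $N$ bounded terms, independent under $\nu_t$, plus $N$ times a quadratic polynomial in $s-p(t)$ with bounded coefficients. Moreover $\hat\psi_{t'}$ is $CN$-Lipschitz in $t'$, so it is enough to check (ii), with some room, at $Ct_*$ values of $t'$. By \eqref{sep2}, \eqref{means} and Hoeffding's inequality,
\begin{equation}\label{atyp}
\nu_t(\text{not $t$-typical})\le Ct_*e^{-c_1N}.
\end{equation}
We choose $t_*=e^{c_1N/4}$ and put $r_*=r(t_*)$.

We claim that \emph{$(\nabla G_0,F_0)$ is $CN$-admissible at every $t$-typical point.} By (ii), only times in $W=[t-\delta,\min(t+\delta,t_*)]$ contribute to $G_0$ and $F_0$. Let $M=\int_W\nu_{t'}\,dt'$, and let $\mathbb E$ denote expectation for the probability $\nu_{t'}\,dt'/M$ on $W$. We have $M\ge c\nu_t/N$. Wherever $\chi_{t'}\ne1$, and in particular at $t'=t-\delta$, we have $\nu_{t'}\le\eta\nu_t$ by (i). So the cutoffs produce only negligible errors, and
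\[
\frac{J\,F_0\cdot\nabla G_0}{M^2}=-\mathbb E[V]\cdot\mathbb E[w\nabla\psi]+O(\eta w)=-\mathbb E[wV\cdot\nabla\psi]+\operatorname{Cov}(V,w\nabla\psi)+O(\eta w).
\]
Use $-V\cdot\nabla\psi=\partial_t\psi+\div V$ and integrate by parts in time. The upper endpoint of $W$ gives a nonnegative term, and we get
\[
-\mathbb E[wV\cdot\nabla\psi]\ge(c_0-C\varepsilon_0-\eta)\,\mathbb E[w].
\]
The expressions in (iii) are $CN$-Lipschitz in the time at which each factor is evaluated. Hence $\partial_t^2\psi\le-N/2$ on $W$, and by the Brascamp--Lieb inequality $t'$ has variance at most $2/N$. Writing the covariance in terms of two independent copies of $t'$,
\[
|\operatorname{Cov}(V,w\nabla\psi)|\le\frac2N\sup_{t',t''\in W}\big|\partial_tV(t')\cdot\partial_t(w\nabla\psi)(t'')\big|\le C\delta w .
\]
Fixing $\varepsilon_0$ and $\delta$ small, we obtain $F_0\cdot\nabla G_0\ge cwM^2/J$. By \eqref{sizes}, $|F_0|^2+|\nabla G_0|^2\le CNwM^2/J$. This proves the claim.

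For $z\le e^{-CN}$ both $G_0$ and $F_0$ vanish. For $z\ge C\sqrt N$ only negative times contribute. There $F_0=m_0e_z$ and $G_0=m_1z$, with constants $m_0\approx1$ and $m_1\approx1/N$. We divide $G_0,F_0,\sigma_0$ by $m_0$. We then redefine $G_0$ to be $z$ for $z\ge N$, and affine for $C\sqrt N\le z\le N$. The pair is $CN$-admissible in these regions too.

Let $A_0$ be symmetric with constant $\Lambda=CN$, such that $A_0\nabla G_0=F_0$ where the pair is admissible. Take $A_0=I$ elsewhere, and also where $\nabla G_0=F_0$. The inadmissible points involve only times $t\ge-C$, and they are not $t$-typical for any $t$. So \eqref{crude}, \eqref{divF} and \eqref{atyp} give, on one period cell of $\{0<z<N\}$,
\begin{equation}\label{cell}
\int|\div F_0-\sigma_0|+\int\frac{|F_0-A_0\nabla G_0|^2}{G_0}\le\eta,\qquad\int\Big(\frac{|F_0|^2+|\nabla G_0|^2}{G_0}+G_0\Big)\le e^{CN}.
\end{equation}
Also, all but $\eta$ of the mass of $\sigma_0$ lies on $t_*$-typical points. Within distance $r_*$ of such a point, the relevant functions $\hat\psi_{t'}$ change by at most $C\sqrt N$. So there $\chi_{t_*}=1$, and only $t'\ge t_*-\delta$ contribute. In that neighborhood, therefore,
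\begin{equation}\label{end}
\begin{gathered}
e^{-CN}\le r_*^2\sigma_0/G_0\le e^{CN},\qquad\sigma_0\le e^{CN},\qquad|\nabla\sigma_0|\le CN\sigma_0/r_*,\\
|F_0|^2+|\nabla G_0|^2\le e^{CN}\sigma_0G_0 .
\end{gathered}
\end{equation}

\subsection{Step 2}
We now attach this structure to both sides of the disc $D=\{|y|\le1,\ z=0\}$. Let $u$ be harmonic off $D$, with $u=0$ on $D$ and $u\to1$ at infinity. The measure $\Delta u$ has density $c_d(1-|y|^2)^{-1/2}$ on $D$, with $c_d\approx\sqrt d$ \cite[Chapter II]{Lan}. It is thus a multiple of the projection of surface measure on $S^{d-1}$. Its mass $\cc$ lies in $[e^{-N^2},1]$, and the part in $\{|y|\ge1-4\kappa\}$ is at most $C\sqrt{d\kappa}\,\cc$.

Put $\kappa=e^{-N^2}$ and $h=e^{-N^3}$. The function $g=u/|z|$ is positive, and is harmonic in $\re^{d+2}$ if $|z|$ is read as the norm of a vector in $\re^3$. Hence $|\nabla^lg|\le(Cd/\kappa)^lg$ for $l=1,2$ in $\{|y|\le1-\kappa/2,\ |z|\le\kappa/4\}$. In particular $g$ is almost constant on sets of diameter $CNh$ there.

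Choose $\theta(y)\in[0,1]$, equal to $1$ for $|y|\le1-2\kappa$ and to $0$ for $|y|\ge1-\kappa$, with $|\nabla\theta|^2\le C\kappa^{-2}\theta(1-\theta)$. Let $G_1=hG_0(\cdot/h)$, $F_1=F_0(\cdot/h)$, $A_1=A_0(\cdot/h)$ and $\sigma_1=h^{-1}\sigma_0(\cdot/h)$. For $z>0$ put
\[
G=(1-\theta)u+\theta gG_1,\qquad F=(1-\theta)\nabla u+\theta(gF_1+G_1\nabla g).
\]
Let $A_*=A_1$ for $|y|\le1-2\kappa$, and $A_*=I$ otherwise. Extend all of these to $z<0$ by reflection. Outside $\{|y|\le1-\kappa,\ |z|\le Nh\}$ we have $G=u$, $F=\nabla u$ and $A_*=I$. Across $D$, $\div F$ equals $(1-\theta)\Delta u$. For $z>0$,
\begin{align*}
\div F={}&\theta\big[g\div F_1+\nabla g\cdot(F_1+\nabla G_1-2e_z)+(G_1-z)\Delta g\big]\\
&+\nabla\theta\cdot\big[g(F_1-e_z)+(G_1-z)\nabla g\big].
\end{align*}
By \eqref{cell}, the terms other than $\theta g\div F_1$ have total integral at most $\cc\,\kappa^{-2}he^{CN}$.

Where $|y|\le1-2\kappa$ we have $F-A_*\nabla G=g(F_1-A_1\nabla G_1)+G_1(I-A_1)\nabla g$. Elsewhere
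\[
\frac{|F-\nabla G|^2}G\le Cg\,\frac{|F_1-\nabla G_1|^2}{G_1}+C\kappa^{-2}g\,(G_1+z).
\]
The right side is needed only for $1-2\kappa\le|y|\le1-\kappa$ and $z\le Nh$, where its integral is at most $\cc\,e^{CN}(\sqrt\kappa+\kappa^{-2}h^2)$.

Finally let $\ell=hr_*e^{-N^4}$. Consider the cubes $Q_j$ of a grid of side $\ell$ that contain a point $(y,z)$ with $|y|\le1-3\kappa$ and $(y,|z|)/h$ being $t_*$-typical. Let $X_j$ be their centers. Put $\sigma=g\sigma_1$ on these cubes and $\sigma=0$ elsewhere, and let $m_j=\int_{Q_j}\sigma$. We have shown that
\begin{equation}\label{model}
\|\div F-\sigma\|_{\rm TV}+\int\frac{|F-A_*\nabla G|^2}G\le\eta\cc .
\end{equation}
In particular $\sum m_j=(1+O(\eta))\cc$. By \eqref{end}, on each $Q_j$,
\begin{equation}\label{cubes}
\sup\sigma\le2\inf\sigma\le e^{N^4},\qquad e^{-3N^4}\le\frac{\ell^2\sigma}G\le e^{-N^4},\qquad|F|^2+|\nabla G|^2\le e^{CN}\sigma G .
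\end{equation}
Thus $G=(1+O(\eta))G(X_j)$ on $Q_j$. Note also that $\log(1/\ell)\ge ct_*\ge e^{cN}$.

\subsection{Step 3}
We replace the absorption $\sigma$ by small obstacles. Define $\varrho_j$ and $\tau_j$ by
\[
\cc\,\varrho_j^{d-2}G(X_j)=m_j,\qquad\tau_j=\varrho_j/\ell .
\]
By \eqref{cubes}, $e^{-2N^3}\le\tau_j\le e^{-N^3/3}$. Let $T_j=\tau_j^{-1/4}$ and $B_j=B(X_j,T_j^2\varrho_j)\subset Q_j$.

Let $(K,A)$ be any obstacle with constant $\Lambda$ and capacity $\cc$. Put $K^j=X_j+\varrho_jK$ and $K'=\bigcup_jK^j$. Let $A'=A((\cdot-X_j)/\varrho_j)$ on $B_j$, and $A'=A_*$ elsewhere. Then $(K',A')$ is an obstacle with constant $\Lambda$, and it is contained in $B(0,2)$. Let $\mu'$ be its equilibrium measure. We claim that for every set $S$ of indices
\begin{equation}\label{stab}
\Big|\mu'\Big(\bigcup_{j\in S}K^j\Big)-\sum_{j\in S}m_j\Big|\le\eta\cc,
\end{equation}
uniformly in $(K,A)$.

Put $\mathcal R=F-A'\nabla G$. Since $|B_j|\le\tau_j^{d/2}\ell^d$, \eqref{model} and \eqref{cubes} give $\int|\mathcal R|^2/G\le\eta\cc$. Let $v$ solve $\div(A'\nabla v)=0$ off $K'$, with $v=\mathbf 1_S(j)$ on $K^j$ and $v\to0$ at infinity. Put $\pi=-\div(A'\nabla v)$. By the symmetry of $A'$, the total mass of $\pi$ is $\mu'(\bigcup_SK^j)$.

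Let $\bar v_j$ be the mean of $v$ over $\partial B_j$, and let $\mu^j$ be the equilibrium measure of the $j$-th copy taken alone. It has mass $m_j/G(X_j)$. Lemma \ref{lem:local}, applied to $v$ or to $1-v$ in $B_j$, shows that
\begin{equation}\label{loc}
\pi|_{K^j}=(\mathbf 1_S(j)-\bar v_j+O(\eta))\mu^j,\qquad v=\bar v_j+O(\eta)\ \text{ on }Y_j,
\end{equation}
where $Y_j$ is the shell $T_j\varrho_j/2<|X-X_j|<T_j\varrho_j$. In particular $\int G\,d|\pi|\le C\cc$.

Test the equation for $v$ with $Gv$ and with $G-1$. Writing $\mathcal E=\int G|\nabla v|_{A'}^2$, which is finite, we get
\begin{gather*}
\mathcal E=\int Gv\,d\pi+\frac12\int v^2\,d(\div F)+\int v\,\mathcal R\cdot\nabla v,\\
\mu'\Big(\bigcup_SK^j\Big)=\int G\,d\pi+\int v\,d(\div F)+\int\mathcal R\cdot\nabla v .
\end{gather*}
The first identity gives $\mathcal E\le C\cc+(\Lambda\eta\cc\,\mathcal E)^{1/2}$, so $\mathcal E\le C\cc$. The second, with \eqref{model} and \eqref{loc}, then gives
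\[
\mu'\Big(\bigcup_SK^j\Big)=\sum_{j\in S}m_j+\sum_j\int_{Q_j}(v-v_{Y_j})\,\sigma+O(\eta\cc),
\]
where $v_{Y_j}$ is the mean of $v$ over $Y_j$. By the Poincar\'e inequality on $Q_j$ and the Cauchy--Schwarz inequality, the square of the second sum is at most
\[
C\cc\sum_j\frac{m_j\ell^2}{|Y_j|}\int_{Q_j}|\nabla v|^2\le C\cc\,\Lambda\mathcal E\,\max_j\frac{\cc\,\tau_j^{d/4-2}}{|B(0,1)|}\le\eta\cc^2 .
\]
This proves \eqref{stab}.

\subsection{Step 4}
By \eqref{stab}, $(K',A')$ has capacity $(1+O(\eta))\cc$. A dilation by some $\lambda\in[1/2,2]$ turns it into an obstacle of capacity $\cc$, and so the construction can be iterated. Start from the centered ball of capacity $\cc$, whose radius is less than $1$, with $A=I$. We obtain obstacles $(K_k,A_k)$, with potentials $U_k$ and equilibrium measures $\mu_k$, such that
\[
K_k=\bigcup_jS_j^k(K_{k-1}),\qquad S_j^k(X)=\lambda_k(X_j+\varrho_jX).
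\]
For a word $\alpha=(j_1,\dots,j_m)$ with $m\le k$, let $B_\alpha^k$ be the image of $\overline{B(0,4)}$ under $S_{j_1}^k\circ\dots\circ S_{j_m}^{k-m+1}$. These balls are nested. The dilate of $B^k_\alpha$ by the factor $T_{j_m}^2/4$ contains a single copy of $(K_{k-m},A_{k-m})$ and nothing else. So Lemma \ref{lem:local} and \eqref{stab} give, for $m<k$ and every $S$,
\begin{equation}\label{cond}
\sum_{j\in S}\mu_k(B^k_{\alpha j})\le2\mu_k(B_\alpha^k)\Big(\sum_{j\in S}\frac{m_j}\cc+\eta\Big).
\end{equation}

Pass to a subsequence along which $\lambda_{k-i}$ converges for every $i$. Then $B_\alpha^k\to B_\alpha$, and $K_k$ converges to the Cantor set $K=\bigcap_m\bigcup_{|\alpha|=m}B_\alpha$. The total volume of the balls of level $m$ tends to $0$. Hence $A_k$ converges in measure to a symmetric matrix $A$ with constant $\Lambda$.

The sets $K_k$ satisfy the capacity density condition uniformly in $k$, with constants depending on $N$. Indeed, a ball centered on $K_k$ contains either a copy of some $(K_i,A_i)$ or a solid ball in $K_k$, of comparable size. So the $U_k$ are uniformly H\"older continuous \cite[Chapter 6]{HKM}. Their energies equal $\cc$. Along a further subsequence they converge, locally uniformly and weakly in $W^{1,2}_{\rm loc}$, to a function $U$ that vanishes on $K$. Then $\mu_k\to\mu=\div(A\nabla U)$. This is a measure of mass $\cc$ on $K$, and it satisfies \eqref{cond} with the balls $B_\alpha$.

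Call $j$ \emph{heavy} for $\alpha$ if $\mu(B_{\alpha j})>4\mu(B_\alpha)m_j/\cc$. By \eqref{cond}, the heavy indices carry at most a fraction $4\eta$ of $\mu(B_\alpha)$. By the strong law of large numbers for martingale differences, for $\mu$-a.e.\ $x$ and all large $m$, at most $5\eta m$ of the first $m$ letters in the address of $x$ are heavy.

We have $4m_j/\cc\le\ell^de^{2N^4}$, and every contraction ratio is at least $\ell e^{-N^4}$. For such $x$ and $m$ it follows that
\[
\mu\big(B(x,(\ell e^{-N^4})^m)\big)\le\big(\ell^de^{2N^4}\big)^{(1-5\eta)m}.
\]
So $\mu$ vanishes on every set of dimension less than
\[
(1-5\eta)\,\frac{d\log(1/\ell)-2N^4}{\log(1/\ell)+N^4}\ge d-e^{-cN}.
\]

Let $\Omega=B(0,10)\setminus K$, which is connected because $K$ is totally disconnected. Let $\zeta\in C_c^\infty(B(0,10))$ equal $1$ on $B(0,5)$. Then $\zeta U\in W_0^{1,2}(\Omega)$, and $\div(A\nabla(\zeta U))=\mu-\rho$ for some $\rho\in C_c^\infty(\Omega)$. By \eqref{riesz}, $\mu=\int\omega_L^X\rho(X)\,dX$, so $\mu\ll\omega_L$. Hence $\dim\omega_L\ge d-e^{-cN}$. This proves Theorem \ref{main}(b).

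\section{An application of Theorem \ref{main}(a)}\label{sec:app}

For perturbations that vanish at the boundary, the gap does not depend on the ellipticity either. The following applies, for instance, to the vanishing trace Carleson perturbations of \cite[Section 6]{CHM} when the unperturbed matrix is continuous on $\overline\Omega$. It requires no rate of vanishing and no regularity of the domain.

\begin{corollary}
Let $\Omega\subset\re^{n+1}$, $n\ge2$, be any domain and $L$ a real elliptic operator. Suppose that $A(X)$ has a limit as $X\to x$ within $\Omega$, for every $x\in\partial\Omega$. Then $\dim\omega_L\le n+1-e^{-4}$.
\end{corollary}
\begin{proof}
We may assume that $\Omega$ is bounded: for an unbounded domain, apply the argument below to its truncations, at the points of $\partial\Omega$. Fix $\Lambda>1$ and $x\in\partial\Omega$. Subtracting a constant antisymmetric matrix from $A$ does not change $L$. After a linear change of variables we may therefore assume that the limit at $x$ is $I$. Then \eqref{ell} holds with the constant $\Lambda$ in $\Omega\cap B$, for a small ball $B$ centered at $x$.

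By Theorem \ref{main}(a), there is a Borel set $S$ of dimension at most $d-\Lambda^{-1}e^{-4\Lambda}$ such that $E=(\partial\Omega\cap\frac12B)\setminus S$ is null for the elliptic measure of each component of $\Omega\cap B$. The capacitary potential of $\frac12\overline B$ in a large ball is at most some $\theta\in(0,1)$ outside $B$. So any $u$ in the lower Perron class of $\mathbf 1_E$ in $\Omega$ satisfies $u\le\theta$ in $\Omega\setminus B$. Then $u-\theta$ is in the lower class of $\mathbf 1_E$ in $\Omega\cap B$, and $u\le\theta$ there as well. By Lemma \ref{lem:sup}, $\omega_L(E)=0$. Now cover $\partial\Omega$ by countably many such neighborhoods, and let $\Lambda\downarrow1$.
\end{proof}

\end{document}
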